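\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pD}{{}^p\!D}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
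\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The generic number of squares in Hilbert's 17th problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11E25, 14P99, 14C25, 14F42}
\keywords{Sums of squares, Pythagoras number, level, Noether--Lefschetz theorem, motives.}

\begin{abstract}
We prove that a very general nonnegative real polynomial of degree $d\geq 2n$ in each of $n$ variables is a sum of $2n$ squares of rational functions, and of no fewer. The lower bound extends to arbitrary varieties: every formally real function field of dimension $n$ over $\RR$ has Pythagoras number at least $2n$. We also determine the level of the function field of a very general hypersurface of large degree without real points in a product of projective lines.
\end{abstract}

\maketitle

\section*{Introduction}

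\subsection{Sums of squares}\label{sos}
By Artin's solution of Hilbert's 17th problem \cite{Artin}, a nonnegative polynomial $f\in\RR[x_1,\dots,x_n]$ is a sum of squares in $\RR(x_1,\dots,x_n)$. The least number of squares required is the \emph{length} of $f$. The \emph{Pythagoras number} $p(K)$ of a field $K$ is the supremum of the lengths of the sums of squares in $K$.

In one variable, two squares suffice, and in two variables four squares suffice (Hilbert \cite{Hilbert}). Cassels, Ellison and Pfister \cite{CEP} showed that four squares may be needed. Colliot-Th\'el\`ene \cite{CT} deduced from the Noether--Lefschetz theorem that they are needed for a very general polynomial of degree $\geq 6$, although sums of three squares are dense (Benoist \cite{Benoist}). For $n\geq 3$, the classical bounds are
$$n+2\leq p(\RR(x_1,\dots,x_n))\leq 2^n.$$
The upper bound is Pfister's \cite{Pfister2}. The lower bound comes from the case $n=2$, by adding one square for each new variable \cite{Cassels}. We refer to \cite{Survey} for a survey, and to \cite{Low,BW} for improvements on Pfister's bound for polynomials of low degree.

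We extend the theorems of Hilbert and Colliot-Th\'el\`ene to any number $n\geq 1$ of variables. For $d$ even, let $P_d$ be the cone of nonnegative polynomials in the space of real polynomials that have degree $\leq d$ in each of $x_1,\dots,x_n$.

\begin{thm}\label{main}
Let $d\geq 2n$ be even.
\begin{enumerate}[(i)]
\item Every polynomial in the interior of $P_d$ is a sum of $2n$ squares in $\RR(x_1,\dots,x_n)$.
\item The elements of $P_d$ that are sums of $2n-1$ squares in $\RR(x_1,\dots,x_n)$ form a countable union of semialgebraic subsets of codimension $>\frac d2-n$.
\end{enumerate}
In particular, a very general $f\in P_d$ has length exactly $2n$. This is the case as soon as the coefficients of $f$ are algebraically independent over $\QQ$.
\end{thm}

Assertion (ii) is the harder one. It is a special case of Theorem \ref{general}, which applies to any smooth projective variety with a real point, and which also yields:

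\begin{thm}\label{main2}
Let $K$ be a formally real, finitely generated extension of $\RR$ of transcendence degree $n\geq 1$. Then $p(K)\geq 2n$.

Moreover, a nonnegative polynomial in $n$ variables of total degree $d\geq 2n^2$, whose coefficients are algebraically independent over $\QQ$, has length $\geq 2n$.
\end{thm}

For arbitrary $K$, this should be compared with the bound $p(K)\geq n+1$ (see \cite{Grimm}). Theorem \ref{main} suggests that $p(\RR(x_1,\dots,x_n))=2n$. We do not prove this equality, because our upper bound does not cover the boundary of $P_d$.

\subsection{Strategy of the proof}
Writing $f$ as a sum of $2n-1$ squares amounts to finding a rational section of a quadric bundle $\cQ_f\to X$, where $X$ is a projective model of the function field. Such a section splits the cohomology of $X$ off that of $\cQ_f$, compatibly with complex conjugation. No such splitting exists if $f$ takes a negative value. We show that if sections exist for a family of polynomials of small codimension, then the splitting, in top degree, propagates to the polynomials
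$$f=-(g_1\cdots g_n)^2,$$
which is absurd.

The difficulty is that the sections are only defined on a ramified covering of the parameter space, about which nothing is known. In Section \ref{sec1}, we show that this covering can be ignored for complexes of sheaves that are built from pieces independent of one of the $g_i$. In Section \ref{sec2}, we show that the cohomology of $\cQ_f$ is of this kind, apart from one piece carried by the finite set $\{g_1=\dots=g_n=0\}$. The Tate twist of that piece is too small for it to pair nontrivially with a cycle of dimension $n$. This is where the number $2n-1$ is used.

Theorems \ref{main} and \ref{main2} are proved in Section \ref{sec3}. The upper bound is independent of the rest. It eliminates one variable at the cost of two squares, by combining the Fej\'er--Riesz factorization with Scharlau's norm principle.

Several ideas have antecedents. Connectivity after an uncontrolled base change is the subject of Nori's theorem \cite{Nori}, which has rational coefficients. Our treatment modulo $2$ is closer to the connectedness theorems of Fulton and Lazarsfeld \cite{FL}, and was influenced by Bhatt's work \cite{Bhatt}. Griffiths and Harris \cite{GH} proved the Noether--Lefschetz theorem by degenerating to a reducible surface. Gabber \cite{Gabber} and Benoist and Ottem \cite{BO} tested cycles against classes that become combinatorial in a degeneration.

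\subsection{Level of function fields}
The \emph{level} $s(K)$ of a field $K$ that is not formally real is the length of $-1$. It is a power of $2$ \cite{Pfister1}, and it is at most $2^n$ for function fields of dimension $n$ over $\RR$ \cite{Pfister2}. In Section \ref{sec4}, we prove:

\begin{thm}\label{main3}
Let $n\geq 1$, and let $2^j$ be the least power of $2$ with $2^j>n$.
\begin{enumerate}[(i)]
\item Let $Y\subset(\PP^1_\RR)^{n+1}$ be a smooth hypersurface of even multidegree $(d,\dots,d)$ without real points, where $d\geq 2n+2$. Then $s(\RR(Y))\leq 2^j$, with equality if $Y$ is very general.
\item A very general hypersurface $Y\subset\PP^{n+1}_\RR$ of even degree $d\geq 2(n+1)^2$ without real points satisfies $s(\RR(Y))\geq 2^j$.
\end{enumerate}
\end{thm}

Unless $n+1$ is a power of $2$, the number $2^j$ is twice the level of the anisotropic quadric of dimension $n$. For instance, we obtain fourfolds of level $8$.

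\subsection{Conventions}\label{conv}
Varieties are separated schemes of finite type over $\RR$, and finite-dimensional real vector spaces are viewed as varieties. A property holds for a very general parameter if it holds outside a countable union of strict algebraic subsets. For semialgebraic sets we refer to \cite[Chapter 2]{BCR}, and for quadratic forms to \cite{Lam}.

Set $\FF:=\ZZ/2$. We let $D(S)$ be the bounded derived category of constructible \'etale sheaves of $\FF$-vector spaces on a variety $S$. All functors are derived. An object over $\Spec\RR$ and its pull-back to $S$ are denoted by the same letter, and the latter is called \emph{constant}. We use the middle perverse t-structure $(\pD^{\leq a},\pD^{\geq a})$ of \cite{BBD}. Whether a complex vanishes, or lies in $\pD^{\leq a}$ or $\pD^{\geq a}$, can be checked on $S(\CC)$ with its Euclidean topology.

\section{A Lefschetz theorem along products}\label{sec1}

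This section contains the two properties of ramified coverings that we need: Corollary \ref{depth} and Proposition \ref{descent}.

\subsection{Setting}\label{setting}
Let $V_1,\dots,V_n$ and $W$ be real vector spaces. Set $V:=V_1\times\dots\times V_n$, and let $p_i:V\to\prod_{l\neq i}V_l$ be the projection that forgets the $i$-th factor. Let $\phi:V\to W$ be a morphism that is homogeneous of degree $2$ with respect to each factor.

Let $T^0$ be a smooth variety of pure dimension $\dim W-e$, endowed with an action of $\Gm$. Let $\nu:T^0\to W$ be a quasi-finite morphism such that $\nu(t\cdot y)=t^2\nu(y)$. We define
$$\cK:=\phi^*\nu_*\FF\in D(V),$$
and we let $u:\FF\to\cK$ be induced by the adjunction morphism $\FF\to\nu_*\FF$.

\subsection{A depth estimate}

\begin{lem}\label{perverse}
One has $\cK\in\pD^{\geq\dim V-e}(V)$.
\end{lem}

\begin{proof}
Direct images by open immersions and by finite morphisms are left t-exact. Hence $\nu_*\FF\in\pD^{\geq\dim W-e}$, and its pull-back to $V\times W$ lies in $\pD^{\geq\dim V+\dim W-e}$.

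If $\iota$ is the inclusion of the zero locus of a function, the inclusion $j$ of the complement is affine, so $j_!$ is t-exact \cite[4.1.3]{BBD}. The triangle $j_!j^*\to\mathrm{id}\to\iota_*\iota^*$ then shows that $\iota^*$ sends $\pD^{\geq a}$ to $\pD^{\geq a-1}$. The graph of $\phi$ is cut out by $\dim W$ equations in $V\times W$, and the lemma follows.
\end{proof}

\begin{cor}\label{depth}
Let $z:Z\to V$ be proper, and let $F_k\subset V$ be the closed set over which the fibers of $z$ have dimension $\geq k$. Let $b\in\ZZ$ be such that $\codim F_k>2k+b+e$ for all $k\geq 1$. Then a morphism $z_*\FF[-b]\to\cK$ that vanishes on $V\setminus F_1$ is zero.
\end{cor}

\begin{proof}
Let $\iota:F_1\to V$ be the inclusion. Such a morphism is induced by a morphism $\iota^*z_*\FF[-b]\to\iota^!\cK$. At the points of $F_k\setminus F_{k+1}$, the stalks of the source lie in degrees $\leq 2k+b$, by proper base change. So the source is in $\pD^{<\dim V-e}$. The target is in $\pD^{\geq\dim V-e}$, by Lemma \ref{perverse} and because $\iota^!$ is left t-exact.
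\end{proof}

\subsection{Elementary complexes}
We call a complex in $D(V)$ \emph{elementary} if it belongs to the triangulated subcategory generated by the images of $p_1^*,\dots,p_n^*$. Constant complexes are elementary.

\begin{prop}\label{descent}
Assume that $T^0(\RR)\neq\varnothing$. Let $\alpha:\cF\to\cG$ be a morphism of elementary complexes, and let $\chi:\cF\to\FF$ be a morphism. If $u\circ\chi$ factors through $\alpha$, then so does $\chi$.
\end{prop}

\begin{proof}
Let $C\in D(\Spec\RR)$ be the direct image of $\FF$ by $T^0\to\Spec\RR$. By adjunction, $u$ is a composition
$$\FF\xrightarrow{u_0}C\xrightarrow{\kappa}\cK,$$
and a real point of $T^0$ provides a retraction $\varrho:C\to\FF$ of $u_0$.

We use the following fact \cite[Proposition 3.7.5]{KS}. Let $p$ be the projection of a vector bundle, with zero section $o$. If the cohomology sheaves of a complex $\cF'$ on the total space are locally constant along the orbits of $\RR_{>0}$, then $p_*\cF'\to o^*\cF'$ is an isomorphism.

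Since $\nu$ is equivariant, this applies to $\nu_*\FF$ on $W(\CC)$. Thus $C\to\nu_*\FF$ is an isomorphism at $0\in W$. As $\phi$ sends the zero section of $p_i$ to $0$, the morphism $\kappa$ is an isomorphism along this zero section. By the homogeneity of $\phi$, the fact also applies to $C$ and $\cK$ on the vector bundle $p_i$. Hence $p_{i*}\kappa$ is an isomorphism, for every $i$.

By adjunction and d\'evissage, $\kappa$ induces a bijection $\Hom(\cF',C)\to\Hom(\cF',\cK)$ for every elementary $\cF'$. Now suppose that $u\circ\chi=\theta\circ\alpha$. Surjectivity for $\cG$ gives $\theta=\kappa\circ\theta'$, and injectivity for $\cF$ gives $u_0\circ\chi=\theta'\circ\alpha$. Therefore $\chi=\varrho\circ\theta'\circ\alpha$.
\end{proof}

\section{An explicit family of quadric bundles}\label{sec2}

To apply Proposition \ref{descent}, we need to isolate the part of the cohomology of our quadric bundles that is not elementary, and to show that algebraic cycles do not detect it. We collect vanishing statements about motives in \S\ref{motives}, and use them in \S\ref{family} to prove Proposition \ref{key}.

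\subsection{Motives}\label{motives}
Let $\DM(S)$ be the category of constructible cdh-motives over $S$ with coefficients in $\FF$, and let $\un$ be its unit. We use the following results of Cisinski and D\'eglise.
\begin{enumerate}[(a)]
\item These categories satisfy the formalism of the six operations, including homotopy invariance, localization, base change, purity for smooth morphisms, and the triangles attached to abstract blow-ups \cite[\S\S5--6]{CD1}.
\item Let $Z$ be a complex variety with structural morphism $p$. The groups $\Hom(\un(a)[i],p^!\un)$ are the higher Chow groups $\mathrm{CH}_a(Z,i-2a;\FF)$ \cite[\S8]{CD1}. In particular, they vanish for all $i$ if $a>\dim Z$.
\item There is an \'etale realization functor $r:\DM(S)\to D(S)$. It commutes with tensor products, inverse images and direct images with proper support, and it sends $\un(a)$ to $\FF$ (\cite[\S9]{CD1}, \cite[\S5.5]{CD2}).
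\end{enumerate}
If $Z\subset S$ is closed, we write $\un_Z$ for the direct image of the unit of $\DM(Z)$. For $M,M'\in\DM(S)$, we write $M\perp M'$ if $\Hom(M_\CC,M'_\CC[i])=0$ in $\DM(S_\CC)$ for all $i\in\ZZ$.

\begin{lem}\label{weights}
Let $z:Z\to S$ be a proper morphism, and let $a\in\ZZ$. Then $z_*\un(a)\perp\un$ in each of the following cases:
\begin{enumerate}[(i)]
\item $S$ is smooth and equidimensional, and $\dim Z<\dim S+a$;
\item $z$ is finite and $a>0$.
\end{enumerate}
\end{lem}

\begin{proof}
We work over $\CC$. Case (i) follows from adjunction, purity and (b).

For (ii), we argue by induction on $\dim S$, and we may assume that $S$ is reduced. Choose a resolution $S_1\to S$ that is an isomorphism outside a closed subset $S_2\subset S$, such that $S_2$ and its inverse image $S_3\subset S_1$ have dimension $<\dim S$. Let $s_l:S_l\to S$ be the natural maps. There is a distinguished triangle
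$$\un\to s_{1*}\un\oplus s_{2*}\un\to s_{3*}\un.$$
By adjunction and proper base change, it suffices to prove (ii) after base change to each $S_l$. For the components of $S_1$ we apply (i), and for $S_2$ and $S_3$ the induction hypothesis.
\end{proof}

The relation $M\perp M'$ does not force morphisms over $\RR$ to vanish. To get around this, we use a truncation of the \v{C}ech motive of $\Spec\CC$, in the spirit of \cite{Voevodsky}. Let $\sigma$ be complex conjugation, and let $E\in\DM(\Spec\RR)$ be the complex of motives of zero-dimensional varieties
$$\Spec\CC\xrightarrow{1+\sigma}\Spec\CC\xrightarrow{1+\sigma}\cdots\xrightarrow{1+\sigma}\Spec\CC,$$
placed in degrees $-3n,\dots,0$. It has an augmentation $\varepsilon:E\to\un$.

\begin{lem}\label{cech}
Let $S$ be a variety.
\begin{enumerate}[(i)]
\item If $M\perp M'$ in $\DM(S)$, then $\Hom(E\otimes M,M'[i])=0$ for all $i$.
\item If $\cF\in D^{<3n}(S)$ and $\cF'\in D^{\geq 0}(S)$, composition with $r(\varepsilon)\otimes\mathrm{id}$ is a bijection $\Hom(\cF,\cF')\to\Hom(r(E)\otimes\cF,\cF')$.
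\end{enumerate}
\end{lem}

\begin{proof}
The motive $E\otimes M$ is an iterated extension of shifts of the direct image of $M_\CC$ by the finite \'etale map $S_\CC\to S$. This gives (i), by adjunction. The cone of $r(\varepsilon)$ is $\FF[3n+1]$, and there are no nonzero morphisms from $\cF[3n]$ or $\cF[3n+1]$ to $\cF'$. This gives (ii).
\end{proof}

\subsection{The quadric bundles attached to products}\label{family}
Let $X$ be a smooth projective geometrically connected variety of dimension $n\geq 1$. Let $\cL_1,\dots,\cL_n$ be line bundles on $X$, and set
$$\cL:=\cL_1\otimes\dots\otimes\cL_n,\qquad V_i:=H^0(X,\cL_i),\qquad W:=H^0(X,\cL^{\otimes 2}).$$
If $S$ is a variety over $W$, we write $\pi:X\times S\to S$ for the projection and $f$ for the tautological section of $\cL^{\otimes 2}$ on $X\times S$. We let $q:\cQ_S\to X\times S$ be the quadric bundle with equation
\begin{equation}\label{quadric}
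v_1^2+\dots+v_{2n-1}^2=fw^2
\end{equation}
in the bundle of lines in $\cL^{\oplus 2n-1}\oplus\cO$. As $q$ and $\pi$ are proper, $q_*$ and $\pi_*$ commute with base change.

We view $V=\prod V_i$ as a variety over $W$ by means of
$$\phi(g_1,\dots,g_n):=-(g_1\cdots g_n)^2.$$
Let $D_i\subset X\times V$ be the zero locus of $g_i$. Let $j:U\to X\times V$ be the complement of $\bigcup D_i$. Set $Z:=\bigcap D_i$, with projection $z:Z\to V$, and define $F_k\subset V$ as in Corollary \ref{depth}. We fix an integer $m\geq n$, and we assume:

\begin{hyp}\label{hypo}
The $V_i$ are nonzero, and $\codim F_k\geq k(m+1)$ for all $k\geq 1$.
\end{hyp}

This implies that $\dim Z\leq\dim V$.

\begin{lem}\label{triangle}
There is a distinguished triangle
$$M_0\to q_*\un\to\Phi\otimes j_!\un$$
in $\DM(X\times V)$, where $M_0$ and $\Phi$ are constant, $(M_0)_\CC$ is a direct sum of motives $\un(-b)[-2b]$ with $b\geq 0$, and $\Phi_\CC\simeq\un(1-n)[2-2n]$.
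\end{lem}

\begin{proof}
For a variety $Y$, let $h(Y)\in\DM(\Spec\RR)$ be the direct image of $\un$. Consider the quadrics
$$Q':=\Big\{\sum v_i^2=0\Big\}\subset\PP^{2n-2}_\RR\qquad\text{and}\qquad A:=\Big\{\sum v_i^2=-1\Big\}\subset\mathbb{A}_\RR^{2n-1}.$$
Set $M_0:=\un\oplus h(Q')(-1)[-2]$, and let $\Phi$ be the cone of $\un\to h(A)$. The motives $(M_0)_\CC$ and $\Phi_\CC$ have the stated form, by the computation of the motives of split projective and affine quadrics (see \cite[\S2]{Vishik}).

The divisor $\{w=0\}\subset\cQ_V$ is $Q'\times X\times V$, and it lies in the smooth locus of $q$. Purity gives a Gysin morphism $h(Q')(-1)[-2]\to q_*\un$ that is compatible with base change on $X\times V$. Together with $\un\to q_*\un$, it defines a morphism $M_0\to q_*\un$. After any base change, localization identifies its cone with the cone of $\un\to q'_*\un$, where $q'$ is the restriction of $q$ to $\{w\neq 0\}$.

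Over $\bigcup D_i$, the locus $\{w\neq 0\}$ is the family of affine cones $\{\sum v_i^2=0\}$. Homotheties contract it to its zero section, so $\un\to q'_*\un$ is an isomorphism. Over $U$, dividing the $v_i$ by $g_1\cdots g_nw$ identifies this locus with $A\times U$, so the cone of $\un\to q'_*\un$ is $\Phi$. We conclude by localization.
\end{proof}

Note that $r(\Phi)\simeq\FF[2-2n]$, since this holds over $\CC$ and $\FF$ has no nontrivial automorphism.

\begin{prop}\label{key}
There is a morphism $\beta:z_*\FF[2-3n]\to\pi_*q_*\FF$ in $D(V)$ with the following properties.
\begin{enumerate}[(i)]
\item The cone of $\beta$ is elementary.
\item Let $s:S\to V\setminus F_1$ be a morphism of varieties. For every morphism $\tau:\pi_*q_*\un\to\un(-n)[-2n]$ in $\DM(S)$, one has $r(\tau)\circ s^*\beta=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $j_i$ be the inclusion of the complement of $D_i$, and consider the localization triangles
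\begin{equation}\label{loc}
\un_{D_i}[-1]\xrightarrow{\partial_i}j_{i!}\un\to\un.
\end{equation}
The tensor product of the $\partial_i$ and of the identity of $\Phi$ is a morphism
$$\partial:B:=\Phi\otimes\un_Z[-n]\to\Phi\otimes j_!\un.$$
The variety $X\times V$ is smooth, and $\dim Z<\dim(X\times V)+(1-n+b)$ for all $b\geq 0$. So $B\perp M_0$, by Lemma \ref{weights} (i). By Lemmas \ref{cech} (i) and \ref{triangle}, the morphism $\varepsilon\otimes\partial$ lifts to a morphism
$$\widetilde\partial:E\otimes B\to q_*\un.$$
The complex $r(B)=\FF_Z[2-3n]$ lies in degree $3n-2$. By Lemma \ref{cech} (ii), there is $\beta_0:r(B)\to q_*\FF$ such that
\begin{equation}\label{beta}
r(\widetilde\partial)=\beta_0\circ(r(\varepsilon)\otimes\mathrm{id}).
\end{equation}
The injectivity in the same lemma shows that $\beta_0$ lifts $r(\partial)$. We set $\beta:=\pi_*\beta_0$.

We prove (i). By the octahedral axiom, the cone of $\beta_0$ is an extension of the cone of $r(\partial)$ by the constant complex $r(M_0)$. Write $\partial$ as a composition of $n$ morphisms, by applying $\partial_1,\dots,\partial_n$ one at a time. By (\ref{loc}), the cone of the $i$-th one is
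$$\Phi\otimes\bigotimes_{l<i}j_{l!}\un\otimes\bigotimes_{l>i}\un_{D_l}[-1].$$
This motive does not involve $g_i$: it is pulled back from $X\times\prod_{l\neq i}V_l$. By proper base change, the image of its realization by $\pi_*$ is in the image of $p_i^*$. This proves (i).

We prove (ii). The base change $z_S$ of $z$ to $S$ is finite. Over $\CC$, the motive $s^*\pi_*B$ is a shift of $z_{S*}\un(1-n)$. So $s^*\pi_*B\perp\un(-n)$, by Lemma \ref{weights} (ii) with $a=1$. By the projection formula and Lemma \ref{cech} (i), the composition
$$\tau\circ s^*\pi_*\widetilde\partial:E\otimes s^*\pi_*B\to\un(-n)[-2n]$$
vanishes. In view of (\ref{beta}), its realization is $r(\tau)\circ s^*\beta\circ(r(\varepsilon)\otimes\mathrm{id})$. Since $z_{S*}\FF[2-3n]$ lies in degree $3n-2$, Lemma \ref{cech} (ii) gives $r(\tau)\circ s^*\beta=0$.
\end{proof}

\begin{rem}
With $2n$ squares in (\ref{quadric}), the motive $\Phi_\CC$ would be a shift of $\un(-n)$. One would then have $a=0$ in the proof of (ii), and Lemma \ref{weights} would not apply.
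\end{rem}

\section{Sums of $2n-1$ and of $2n$ squares}\label{sec3}

We prove the general lower bound in \S\S\ref{trace}--\ref{lower} and the upper bound in \S\ref{upper}. Theorems \ref{main} and \ref{main2} are deduced in \S\ref{proofs}.

\subsection{Positivity and the trace map}\label{trace}
We keep the notation of \S\ref{family}. Poincar\'e duality on $X$ provides a trace map $\tr:\pi_*\un\to\un(-n)[-2n]$. We also write $\tr$ for its realization $\pi_*\FF\to\FF[-2n]$, and for their base changes. We let $q^*:\pi_*\FF\to\pi_*q_*\FF$ be the pull-back morphism, and similarly for motives.

\begin{lem}\label{negative}
Let $f\in W(\RR)$ be negative at some point $x\in X(\RR)$. Then, over the point $f:\Spec\RR\to W$, the morphism $\tr:\pi_*\FF\to\FF[-2n]$ does not factor through $q^*$.
\end{lem}

\begin{proof}
Write $H^*(\Spec\RR,\FF)=\FF[\omega]$, and let $[x]\in H^{2n}(X,\FF)$ be the class of $x$ in \'etale cohomology. For every $k\geq 0$, one has $\tr(\omega^k\cdot[x])=\omega^k\neq 0$.

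The morphism $q:\cQ_f\to X$ is smooth over $x$, and its fiber $Q$ at $x$ has no real point. Hence $H^k(Q,\FF)=H^k(Q(\CC)/\sigma,\FF)$ vanishes for $k>2\dim Q$. The class $q^*(\omega^k\cdot[x])$ is supported on $Q$, so it comes from $H^k(Q,\FF)$ by purity. It therefore vanishes for large $k$.
\end{proof}

\subsection{The lower bound}\label{lower}

\begin{thm}\label{general}
Assume that Hypothesis \ref{hypo} holds and that $X(\RR)\neq\varnothing$. Then the set $\Sigma\subset W(\RR)$ of sums of $2n-1$ squares of rational sections of $\cL$ is a countable union of semialgebraic subsets of codimension $>m-n$.
\end{thm}

\begin{proof}
Fix a very ample line bundle $\cH$ on $X$. For $N\geq 0$, let $Y_N$ be the variety of tuples $(f,v_1,\dots,v_{2n-1},w)$ that satisfy (\ref{quadric}), where $f\in W$, $v_i\in H^0(X,\cL\otimes\cH^{\otimes N})$ and $w\in H^0(X,\cH^{\otimes N})\setminus\{0\}$. The image $\Sigma_N$ of $Y_N(\RR)$ in $W(\RR)$ is a nonzero semialgebraic cone, and $\Sigma=\bigcup_N\Sigma_N$. Suppose for contradiction that some $\Sigma_N$ has codimension $e\leq m-n$.

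\smallskip
\emph{Step 1: a family of representations.}
Choose a linear form $\lambda$ on $W$ such that $\Sigma_N\cap\{\lambda=1\}$ has dimension $\dim W-e-1$. Choose a semialgebraic section of $Y_N(\RR)\to\Sigma_N$ over this set, and let $T_1\subset Y_N$ be an irreducible component of maximal dimension of the Zariski closure of its image. Then $T_1$ has dimension $\dim W-e-1$, it is generically finite over its image in $W$, and its real points are Zariski-dense. After shrinking $T_1$, we may assume that it is smooth and quasi-finite over $W$.

Set $T^0:=\Gm\times T_1$, and define $\nu:T^0\to W$ by $\nu(t,f,v,w):=t^2f$. Since $\lambda\circ\nu=t^2$, the morphism $\nu$ is quasi-finite. We are thus in the setting of \S\ref{setting}, and $T^0(\RR)\neq\varnothing$. By the theorems of Nagata and Hironaka, $\nu$ extends to a proper morphism $\bar\nu:T\to W$, where $T$ is smooth and contains $T^0$ as a dense open subset.

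\smallskip
\emph{Step 2: extending the trace over $T$.}
The point $[tv_1:\dots:tv_{2n-1}:w]$ is a rational section of $q:\cQ_T\to X\times T$. Resolving its graph gives a smooth variety $\Gamma$ and a proper birational morphism $\gamma:\Gamma\to X\times T$ that factors through $q$. By purity, $\gamma^!\un\simeq\un$. Consider the composition
$$\un\to q_*\un\to\gamma_*\un\simeq\gamma_*\gamma^!\un\to\un$$
in $\DM(X\times T)$. It belongs to $\Hom(\un,\un)=\FF$, and it is an isomorphism over the dense open set where $\gamma$ is one. So it is the identity. Applying $\pi_*$ and composing with the trace, we obtain a morphism in $\DM(T)$
$$\tau:\pi_*q_*\un\to\un(-n)[-2n]\qquad\text{such that}\qquad\tau\circ q^*=\tr.$$

\smallskip
\emph{Step 3: extending the trace over $V$.}
Set $S:=T\times_WV$, with projection $s:S\to V$. Proper base change and restriction to $T^0$ give a morphism $s_*\FF=\phi^*\bar\nu_*\FF\to\cK$, whose composition with $\FF\to s_*\FF$ is $u$. The pull-back of $r(\tau)$ to $S$ gives by adjunction a morphism $\pi_*q_*\FF\to s_*\FF[-2n]$ in $D(V)$. Composing the two, we get
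$$\theta:\pi_*q_*\FF\to\cK[-2n]\qquad\text{such that}\qquad\theta\circ q^*=u[-2n]\circ\tr.$$

By Proposition \ref{key} (ii), applied to $s^{-1}(V\setminus F_1)$, the morphism
$$(\theta\circ\beta)[2n]:z_*\FF[2-n]\to\cK$$
vanishes on $V\setminus F_1$. For $k\geq 1$, we have
$$\codim F_k\geq k(m+1)>2k+m-2\geq 2k+(n-2)+e.$$
So Corollary \ref{depth}, with $b=n-2$, shows that $\theta\circ\beta=0$. Therefore $\theta$ factors through the cone $\cG$ of $\beta$.

The complex $\cG$ is elementary by Proposition \ref{key} (i), and $\pi_*\FF$ is constant. Apply Proposition \ref{descent}, after a shift by $2n$, to the composition $\pi_*\FF\to\pi_*q_*\FF\to\cG$ and to the trace. We conclude that $\tr$ factors through $q^*$ in $D(V)$.

\smallskip
\emph{Step 4: the contradiction.}
Restrict this factorization to a point $g\in V(\RR)$ with all $g_i\neq 0$. As $X(\RR)$ is Zariski-dense in $X$, the section $\phi(g)=-(g_1\cdots g_n)^2$ is negative at some real point. This contradicts Lemma \ref{negative}.
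\end{proof}

\begin{lem}\label{examples}
Hypothesis \ref{hypo} holds in the following two cases:
\begin{enumerate}[(i)]
\item $X=(\PP^1_\RR)^n$, and $\cL_i$ is the pull-back of $\cO(m)$ by the $i$-th projection;
\item $X$ is arbitrary, and $\cL_i=\cH^{\otimes m_i}$ with $\cH$ very ample and $m_i\geq m$.
\end{enumerate}
\end{lem}

\begin{proof}
We argue on complex points. In case (i), $\dim V_i=m+1$, and the dimension of $z^{-1}(g)$ is the number of indices $i$ with $g_i=0$.

In case (ii), set $X_0:=X$ and $X_i:=\{g_1=\dots=g_i=0\}$. If $\dim X_n\geq k\geq 1$, then $\dim X_i=\dim X_{i-1}\geq 1$ for at least $k$ indices $i$. For such an index, $g_i$ vanishes on a positive-dimensional component of $X_{i-1}$. Any $m+1$ points of $X$ impose independent conditions on $V_i$. Hence, for fixed $g_1,\dots,g_{i-1}$, the section $g_i$ lies in a finite union of linear subspaces of codimension $\geq m+1$. Adding these contributions gives $\codim F_k\geq k(m+1)$.
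\end{proof}

\subsection{The upper bound}\label{upper}
Let $\cT_n\subset\RR(x_1,\dots,x_n)$ be the ring of the fractions $f/\prod_i(1+x_i^2)^\delta$, where $\delta\geq 0$ and $f$ has degree $\leq 2\delta$ in each variable. It is the coordinate ring of a product of $n$ circles, that is, the ring of real trigonometric polynomials on the torus $\mathbb{T}^n:=\PP^1(\RR)^n$. It is integrally closed, and it is dense in the ring of continuous functions on $\mathbb{T}^n$. We call an element of $\cT_n$ \emph{positive} if it is $>0$ at every point of $\mathbb{T}^n$.

\begin{prop}\label{step}
Let $f\in\cT_n$ be positive. There exist a positive $c\in\cT_{n-1}$ and $y_1,\dots,y_4\in\RR(x_1,\dots,x_n)$ such that
\begin{equation}\label{four}
f=y_1^2+y_2^2+c\,(y_3^2+y_4^2).
\end{equation}
\end{prop}

\begin{proof}
Set $k:=\RR(x_1,\dots,x_{n-1})$ and $t:=x_n$. Write $f=h/(1+t^2)^\delta$ with $\delta>0$ even and $h\in\cT_{n-1}[t]$. It suffices to treat $h$. This polynomial has degree $2\delta$, its leading coefficient $a$ is positive, and it has no real root above any point of $\mathbb{T}^{n-1}$.

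Let $\alpha_1,\dots,\alpha_{2\delta}$ be the roots of $h$ in an algebraic closure $\bar k$, and fix $\sqrt a$ and $i=\sqrt{-1}$ in $\bar k$. For each sign $\epsilon$ and each subset $I\subset\{1,\dots,2\delta\}$ with $\delta$ elements, set
$$\eta_{\epsilon,I}:=\epsilon\sqrt a-ia\Big(\sum_{l\in I}\alpha_l-\sum_{l\notin I}\alpha_l\Big),\qquad\text{and}\qquad R(s):=\prod_{\epsilon,I}(s-\eta_{\epsilon,I}).$$
The coefficients of $R$ are universal real polynomials in those of $h$. So $R\in\cT_{n-1}[s]$, and the same formulas give the roots of its specialization at any $b\in\mathbb{T}^{n-1}$.

\smallskip
\emph{If $\eta=\eta_{\epsilon,I}$ is a simple root of $R$, then $h$ is a sum of two squares in $k(\eta)[t]$.}
Indeed, set $h_1:=\sqrt a\prod_{l\in I}(t-\alpha_l)$ and $h_2:=\sqrt a\prod_{l\notin I}(t-\alpha_l)$. As $\eta$ determines $(\epsilon,I)$, an automorphism of $\bar k$ over $k(\eta)$ fixes $\sqrt a$. Moreover, either it fixes $i$, $h_1$ and $h_2$, or it sends $i$ to $-i$ and exchanges $h_1$ and $h_2$. In both cases, it fixes the two polynomials that are squared in
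$$h=\Big(\frac{h_1+h_2}{2}\Big)^2+\Big(\frac{h_1-h_2}{2i}\Big)^2.$$

\smallskip
\emph{Construction of $c$.}
At $b\in\mathbb{T}^{n-1}$, take the positive square root of $a(b)$, and let $I$ index the roots of $h(b,t)$ in the upper half-plane. The corresponding root of $R(b,s)$ is the real number
$$\eta_0(b):=\sqrt{a(b)}+a(b)\sum_l|\mathrm{Im}\,\alpha_l(b)|.$$
Every other choice of $(\epsilon,I)$ gives a root with strictly smaller real part. In particular, $\eta_0(b)$ is a simple root. By continuity of roots and compactness, $\eta_0$ is continuous, and there is $\mu>0$ such that, for all $b$, the other roots have real part $<\eta_0(b)-\mu$. Choose $s_0\in\cT_{n-1}$ with $\eta_0-\mu<s_0<\eta_0$.

The monic irreducible factors of $R$ in $k[s]$ lie in $\cT_{n-1}[s]$, because $\cT_{n-1}$ is integrally closed. Let $R_1$ be the product of those that have multiplicity one. Being a simple root of $R(b,s)$, the number $\eta_0(b)$ is a simple root of $R_1(b,s)$, and it is the only real root $\geq s_0(b)$. As $R_1$ is monic, it follows that $c:=-R_1(s_0)\in\cT_{n-1}$ is positive.

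\smallskip
\emph{Conclusion.}
Consider the quadratic form $\psi:=\langle 1,1,-h,-h\rangle$ over $k(t)$. For each root $\eta$ of $R_1$, we have seen that $h$ is a sum of two squares in $k(\eta)(t)$, so $\psi$ is hyperbolic over this field. By Scharlau's norm principle \cite[Chapter VII, \S4]{Lam}, every nonzero norm from a finite extension over which $\psi$ is hyperbolic is a similarity factor of $\psi$.

Now $-c=R_1(s_0)$ is a product of norms of elements $s_0-\eta$. Hence $\psi\simeq-c\,\psi$. This means that $\langle 1,-h\rangle\otimes\langle 1,1,c,c\rangle$ is hyperbolic. So $\langle 1,1,c,c\rangle\simeq h\langle 1,1,c,c\rangle$, and this form represents $h$.
\end{proof}

\begin{cor}\label{twon}
If $n\geq 1$, a positive $f\in\cT_n$ is a sum of $2n$ squares in $\RR(x_1,\dots,x_n)$.
\end{cor}

\begin{proof}
The case $n=1$ is classical. If $n\geq 2$, induction shows that the element $c$ in (\ref{four}) is a sum of $n-1$ terms, each of which is a sum of two squares. Since sums of two squares are closed under multiplication, the same is true of $c\,(y_3^2+y_4^2)$.
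\end{proof}

\subsection{The length of a very general polynomial}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Set $m:=d/2$. If $f$ is in the interior of $P_d$, then $f-\mu\prod_i(1+x_i^2)^m\in P_d$ for some $\mu>0$. So $f/\prod_i(1+x_i^2)^m\in\cT_n$ is positive, and it is a sum of $2n$ squares by Corollary \ref{twon}. The denominator is a sum of two squares, and (i) follows.

Assertion (ii) is Theorem \ref{general} in the case of Lemma \ref{examples} (i).

Finally, the boundary of $P_d$ and the sets $\Sigma_N$ in the proof of Theorem \ref{general} are semialgebraic sets defined over $\QQ$, and they have empty interior. Each of them is thus contained in a hypersurface defined over $\QQ$. So they contain no polynomial with algebraically independent coefficients.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $X$ be a smooth projective model of $K$. Since $K$ is formally real, $X$ is geometrically connected and $X(\RR)\neq\varnothing$. Take $\cL_i:=\cH^{\otimes n}$ with $\cH$ very ample. By Lemma \ref{examples} (ii), Theorem \ref{general} applies with $m=n$.

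The sections of $\cL^{\otimes 2}$ that are positive on $X(\RR)$ form an open subset of $W(\RR)$. It is nonempty, as it contains the sum of the squares of a basis of $H^0(X,\cL)$. By Baire's theorem, it contains some $f\notin\Sigma$. Let $g$ be a nonzero section of $\cL$. Then $f/g^2\in K$ is a sum of squares by Artin's theorem \cite[\S6.1]{BCR}, but it is not a sum of $2n-1$ squares. Hence $p(K)\geq 2n$.

For the second assertion, write $d/2=m_1+\dots+m_n$ with $m_i\geq n$. Apply Theorem \ref{general} to $X=\PP^n_\RR$ and $\cL_i=\cO(m_i)$, and conclude as in the proof of Theorem \ref{main}.
\end{proof}

\begin{rem}
Grouping the squares in pairs gives a sharp form of the Fej\'er--Riesz theorem with denominators. Every positive trigonometric polynomial in $n$ variables is a sum of $n$ squared moduli of complex rational functions, and $n$ cannot be replaced by $n-1$.
\end{rem}

\section{The level of a very general hypersurface}\label{sec4}

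Theorem \ref{main3} follows from the previous results and from a classical relation between the length of a polynomial and the level of its zero locus.

\begin{lem}\label{knebusch}
Let $f\in\RR[x_1,\dots,x_{n+1}]$ be irreducible and nonnegative, and let $L$ be the fraction field of $\RR[x_1,\dots,x_{n+1}]/(f)$. For $l\geq 0$, the following are equivalent:
\begin{enumerate}[(i)]
\item $s(L)\leq 2^l$;
\item $f$ has length $\leq 2^{l+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi$ be the sum of $2^{l+1}$ squares, which is a Pfister form. Assertion (i) means that $\psi$ is hyperbolic over $L$. Assertion (ii) means that $f\psi\simeq\psi$ over $\RR(x_1,\dots,x_{n+1})$. Knebusch's norm theorem \cite[Theorem 4.2]{Knebusch} states that these two conditions are equivalent for any anisotropic form over the base field, provided that the leading coefficient of $f$ in the lexicographic order is $1$. This coefficient is positive, so we may rescale $f$ to make it $1$.
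\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
In both cases, $Y$ is a smooth ample hypersurface of positive dimension, so its affine equation $f$ is irreducible. The real locus of the ambient variety is connected and does not meet $Y$. We may thus assume that the homogeneous equation of $Y$ is positive on it.

In case (i), $f$ lies in the interior of the cone $P_d$ in $n+1$ variables. By Theorem \ref{main}, it has length $\leq 2n+2$, with equality if $Y$ is very general. In case (ii), it has length $\geq 2n+2$ by Theorem \ref{main2}. Since $2n+2\leq 2^{l+1}$ if and only if $l\geq j$, Lemma \ref{knebusch} concludes the proof.
\end{proof}

\end{document}
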